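\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Berg}{Berg}
\DeclareMathOperator{\csm}{csm}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\RRn}{RR}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
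\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Todd genus of a tropical manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14T20 (05B35, 14C40)}

\begin{document}

\begin{abstract}
L\'opez de Medrano, Rinc\'on and Shaw defined Chern classes of tropical manifolds, and conjectured that the Todd genus of a compact tropical manifold is its topological Euler characteristic. We prove this in every dimension, with no assumption of realizability, projectivity or rationality. More generally, we prove the Hirzebruch--Riemann--Roch formula for the sheaves of tropical $p$-forms, and we write the Riemann--Roch number of a divisor as an Euler integral of local invariants. This yields Tsutsui's conjecture on divisors in moderate position. As Fink, Shaw and Speyer do for the $\omega$ invariant, we localize tautological classes to stars, and evaluate the local terms on Schubert matroids.
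\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $M$ be a loop-free matroid of rank $r$ on $E$, and write $e_S\in\RR^E$ for the indicator vector of $S\subseteq E$. The \newword{Bergman fan} $\Berg(M)$ is the set of $z\in\RR^E/\RR e_E$ all of whose level sets $\{i: z_i\ge t\}$ are flats. It has dimension $r-1$. Put $\TT=\RR\cup\{\infty\}$. Near a point of $\Berg(M)\times\TT^s$, an \newword{affine function} is a real constant plus an integer linear form that does not involve the coordinates which are infinite at that point.

A \newword{tropical manifold} $X$ of dimension $d$ is a Hausdorff space with charts onto open subsets of spaces $\Berg(M)\times\TT^s$ of dimension $d$, whose transition maps preserve the sheaves of affine functions. The points having an infinite coordinate form the \newword{boundary}, which may cross itself. We write $X^\circ$ for its complement. \textbf{Throughout, $X$ is compact.}

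The sheaf $\cF^p$ of tropical $p$-forms is spanned over $\RR$ by the wedges of differentials of $p$ affine functions, regarded as forms on the facets of $X$. Tropical cohomology is $H^{p,q}(X)=H^q(X,\cF^p)$ \cite{IKMZ}, and $h^{p,q}(X)$ is its dimension. Cap product with $[X]$ is an isomorphism $H^{p,q}(X)\to H_{d-p,d-q}(X)$ \cite{JRS,GS}. So a tropical cycle of codimension $k$ has a class in $H^{k,k}(X)$.

L\'opez de Medrano, Rinc\'on and Shaw \cite{LRS20} defined a sum $\csm(M)$ of tropical cycles in $\Berg(M)$, one in each dimension, whose weights are signed products of $\beta$-invariants. In \cite{LRS23} they showed that $\csm(M)$ depends only on the set $\Berg(M)$ and its lattice. The cycles $\csm(M)\times([\TT]+[\infty])^s$ in the charts therefore glue to a cycle $\csm(X)$. The \newword{Chern class} $c_k(X)\in H^{k,k}(X)$ is the class of its part of codimension $k$.

Write $c(X)=\prod_{i=1}^d(1+\xi_i)$ formally, and put
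\[ \td(\xi)=\frac{\xi}{1-e^{-\xi}},\qquad \Td(X)=\prod_i\td(\xi_i). \]
As $\cF^0=\RR$, the tropical counterpart of the arithmetic genus is the topological Euler characteristic $\chi(X)$.

\begin{conj}[\cite{LRS23}]\label{ToddConj}
For every compact tropical manifold, $\int_X\Td(X)=\chi(X)$.
\end{conj}

For curves this is elementary. For surfaces it is Noether's formula, which Shaw \cite{Shaw} proved for one class of surfaces and \cite{LRS23} extended to surfaces with a Delzant face structure. Cartwright \cite{Cartwright} has a related formula for tropical complexes. When $X$ is an integral affine manifold, the conjecture says that $\chi(X)=0$, which follows from a theorem of Sullivan \cite{Sullivan}. We know of no earlier proof for all surfaces, or in any higher dimension.

Call a function \newword{tame} if it is locally built from affine functions by sums, maxima and minima. A \newword{divisor} $D$ is given by tame local equations whose differences are affine. Its corner locus is a cycle, with a class $[D]\in H^{1,1}(X)$. Its \newword{Riemann--Roch number} is
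\[ \RRn(X;D)=\int_X e^{[D]}\Td(X). \]

The \newword{local cone} of $X$ at $x$ is its tangent cone in a chart, with the coordinates that are infinite at $x$ omitted. A closed subset $D\subset X$ is a \newword{hypersurface in moderate position} if two conditions hold at each of its points. First, in some chart $\Berg(M)\times\TT^s$ we have $D=\Berg(M')\times\TT^s$ with $M'$ loop-free and $\rank M'=\rank M-1$. Second, the lineality space of the local cone of $D$ is properly contained in that of $X$.

\begin{conj}[Tsutsui \cite{Tsutsui}]\label{ModerateConj}
If $D$ is a hypersurface in moderate position, then $\RRn(X;D)=\chi(X\setminus D)$.
\end{conj}

Tsutsui proved this for surfaces with a Delzant face structure.

\subsection{Main results}
Our first result is the Hirzebruch--Riemann--Roch formula for all the sheaves $\cF^p$ at once.

\begin{theorem}\label{HRR}
For every compact tropical manifold $X$ of dimension $d$,
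\[ \sum_{p,q}(-1)^q\,h^{p,q}(X)\,y^p=\int_X\prod_{i=1}^d(1+ye^{-\xi_i})\td(\xi_i). \]
In particular, taking $y=0$, Conjecture~\ref{ToddConj} holds.
\end{theorem}

At $y=1$ this is a tropical form of Hirzebruch's signature formula. At $y=-1$ it computes $\int_Xc_d(X)$; compare Rau's Poincar\'e--Hopf theorem \cite{Rau}.

For a divisor $D$, Definition~\ref{LocalNumber} attaches to each $x\in X$ a number $\chi_x(D)$, which depends only on the local cone and the local equation at $x$. If a function $f$ is constant on the open cells $C$ of a cell decomposition of $X$, we put $\int_Xf\,d\chi=\sum_C(-1)^{\dim C}f(C)$.

\begin{theorem}\label{DivisorRR}
For every divisor $D$ on $X$, we have $\RRn(X;D)=\int_X\chi_x(D)\,d\chi$.
\end{theorem}

We prove Theorems~\ref{HRR} and~\ref{DivisorRR} in Section~\ref{SumSection}. In Section~\ref{SpecialSection} we compute the local numbers for two kinds of divisor. The first computation gives:

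\begin{theorem}\label{Moderate}
Conjecture~\ref{ModerateConj} holds.
\end{theorem}

The second involves the invariant $\omega(M)$ of \cite{FSS}, which is the coefficient of $t^{\rank M}$ in Speyer's polynomial $g_M(t)$. For $x\in X^\circ$, choose a matroid $M_x$ without loops or coloops whose Bergman fan is the local cone at $x$. (A coloop can be replaced by a parallel pair.) Let $\kappa(M_x)$ be its number of connected components.

\begin{cor}\label{OmegaCor}
If $X$ has no boundary, then
\[ \int_Xe^{c_1(X)}\Td(X)=\int_X(-1)^{\rank M_x-\kappa(M_x)}\,\omega(M_x)\,d\chi . \]
\end{cor}

Two steps of the proof have counterparts in \cite{FSS}. There a polynomial in the tautological classes of \cite{BEST} is studied by restricting it to the star of each cone, where it becomes an invariant of smaller matroids. That invariant is then evaluated by a Brianchon--Gram expansion into Schubert matroids, which refines the one of Derksen and Fink \cite{DF}. We do the same on a space glued from many Bergman fans. Sections~\ref{FanSection} and~\ref{SchubertSection} treat the local terms; Euler characteristics and Todd classes for a single matroid appear earlier in \cite{LLPP,Cheng}. Sections~\ref{CellSection} and~\ref{FamilySection} show that Chern numbers of $X$ can be computed on stars. Section~\ref{SumSection} adds up the stars, imitating the classical computation of the arithmetic genus of a semistable fiber.

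\section{Chow rings of matroidal fans}\label{FanSection}

A rational fan is \newword{matroidal} if its support, with its lattice, is isomorphic to some $\Berg(M)$. We recall some standard facts; see \cite{FR} and \cite[Section 3]{FSS}.

Let $z\in\Berg(M)$ have level sets $\emptyset=F_0\subset F_1\subset\dots\subset F_k=E$. The tangent cone at $z$ is $\Berg(\gr^zM)$, where $\gr^zM=\bigoplus_iM|F_i/F_{i-1}$. The lineality space of $\Berg(M)$ is spanned by the vectors $e_C$ for the connected components $C$. We have $\Berg(M_1\oplus M_2)\cong\Berg(M_1)\times\Berg(M_2)\times\RR$, and $\Berg(M_1)\times\Berg(M_2)$ is the Bergman fan of a parallel connection. It follows that products and stars of matroidal fans are matroidal, as are quotients by rational subspaces of the lineality space.

Let $\Sigma$ be a unimodular matroidal fan. Let $A(\Sigma)$ be the real Chow ring of its toric variety, with one generator $x_u$ for each primitive ray vector $u$. For a cone $\sigma$ put $x_\sigma=\prod_{u\in\sigma}x_u$. The degree map sends $x_\sigma$ to $1$ for each maximal cone $\sigma$, and vanishes in lower degrees. A class $a$ has the Minkowski weight $\sigma\mapsto\deg(ax_\sigma)$, and $\deg(ax_\sigma)$ is the degree of the restriction of $a$ to the star of $\sigma$. A conewise linear function $f$ has the class $[f]=\sum_uf(u)x_u$, whose Minkowski weight is the corner locus of $f$.

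The \newword{canonical compactification} $\overline\Sigma$ is obtained by closing each cone $[0,\infty)^k$ up to $[0,\infty]^k$. It is a compact tropical manifold with one boundary divisor for each ray.

\begin{theorem}[Amini--Piquerez \cite{AP}]\label{APThm}
We have $H^{p,q}(\overline\Sigma)=0$ for $p\ne q$. Sending $x_u$ to the class of the corresponding boundary divisor gives a ring isomorphism $A(\Sigma)\to\bigoplus_pH^{p,p}(\overline\Sigma)$, which takes $\deg$ to evaluation on $[\overline\Sigma]$. The ring $A(\Sigma)$ satisfies Poincar\'e duality, so each Minkowski weight on $\Sigma$ comes from a unique class.
\end{theorem}

Near $z$, the cycle $\csm(M)$ agrees with $\csm(\gr^zM)$. This is visible in the weights, and it reflects the restriction of tautological Chern roots to stars \cite[Lemma 3.3]{FSS}. The cycles are also compatible with multiplying a fan by $\RR^k$. Since $\beta$ vanishes on disconnected matroids, the $k$-dimensional part of $\csm(M)$ has nonzero weight only where the tangent cone has a $k$-dimensional lineality space.

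Along an open cone of $\Sigma$ the tangent cone is constant, and its lineality space contains that cone. Hence $\csm(|\Sigma|)$ is a sum of Minkowski weights on $\Sigma$. Let $\gamma_\Sigma\in A(\Sigma)$ be the corresponding class. It restricts to the class $\gamma$ of each star, and it pulls back to the class $\gamma$ of each unimodular refinement.

For a total Chern class $c$, write $\Td(c)$ for its Todd class. For $a\in A(\Sigma)$, define
\begin{equation}\label{LocalChi}
\chi(\Sigma,a)=\deg\Big(a\,\Td(\gamma_\Sigma)\prod_u\td(x_u)\Big).
\end{equation}

\begin{lemma}\label{Invariance}
\begin{enumerate}
\item If $\pi:\Sigma'\to\Sigma$ is a unimodular refinement, then $\chi(\Sigma',\pi^*a)=\chi(\Sigma,a)$.
\item If $\Delta$ is a complete unimodular fan and $\cE$ is a vector bundle on its toric variety $X_\Delta$, then $\chi(\Sigma\times\Delta,a\otimes\ch\cE)=\chi(\Sigma,a)\,\chi(X_\Delta,\cE)$.
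\end{enumerate}
\end{lemma}

\begin{proof}
The product $\prod_u\td(x_u)$ is the Todd class of the smooth toric variety of $\Sigma$. A proper birational toric morphism pushes Todd class forward to Todd class \cite[Section 5.3]{Fulton}. Pushforward also preserves $\deg$, since it sends $x_{\sigma'}$ to $x_\sigma$ for maximal cones $\sigma'\subseteq\sigma$. So (1) follows from the projection formula. For (2), use $\gamma_{\Sigma\times\Delta}=\gamma_\Sigma\otimes1$ and Riemann--Roch on $X_\Delta$.
\end{proof}

\begin{definition}\label{LocalNumber}
Let $f$ be a local equation for a divisor $D$ at $x$. Choose a unimodular fan $\Sigma$, supported on the local cone at $x$, on which the germ of $f-f(x)$ is conewise linear. Put $\chi_x(D)=\chi(\Sigma,e^{[f]})$.
\end{definition}

Any two such fans have a common unimodular refinement, so the choice does not matter.

\section{Reduction to Schubert matroids}\label{SchubertSection}

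Let $X_E$ be the permutahedral variety. A matroid $M$ of rank $r$ on $E$ has tautological $K$-classes $\cS_M$ and $\cQ_M$ on $X_E$, of ranks $r$ and $|E|-r$, whose sum is trivial \cite{BEST}. For $M$ loop-free, let $\Sigma_M$ be the subfan of the permutahedral fan supported on $\Berg(M)$. By \cite[Theorem C]{BEST}, the class $c_{|E|-r}(\cQ_M)$ is the Minkowski weight of $\Sigma_M$, and $c(\cS_M)$ restricts to $\gamma_{\Sigma_M}$. If $M$ has a loop, then $c_{|E|-r}(\cQ_M)=0$.

Write $\lambda_y\cE=\sum_py^p\bigwedge^p\cE$. We have
\[ \ch(\lambda_{-1}\cQ_M^\vee)=c_{|E|-r}(\cQ_M)\Td(\cQ_M)^{-1}=c_{|E|-r}(\cQ_M)\Td(\cS_M). \]
So Riemann--Roch on $X_E$ gives, for $M$ loop-free and any $K$-class $\cE$,
\begin{equation}\label{OnPermutahedron}
\chi(\Sigma_M,\ch\cE)=\chi(X_E,\lambda_{-1}\cQ_M^\vee\cdot\cE).
\end{equation}

For a total Chern class $c=\prod(1+\xi_i)$, put
\[ \Lambda(c)=\prod_i\frac{1+ye^{-\xi_i}}{1+y}. \]
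Roots equal to zero do not affect $\Lambda(c)$, and $\Lambda(cc')=\Lambda(c)\Lambda(c')$. For a matroidal fan $\Sigma$, let $P_\Sigma(y)=\sum_py^p\dim\cF^p_0$, where $\cF^p_0$ is the stalk at the origin.

\begin{prop}\label{LocalRR}
If $\Sigma$ is a unimodular matroidal fan of dimension $m$, then
\[ (1+y)^m\,\chi(\Sigma,\Lambda(\gamma_\Sigma))=P_\Sigma(y). \]
In particular, $\chi(\Sigma,1)=1$.
\end{prop}

\begin{proof}
By Lemma~\ref{Invariance} we may take $\Sigma=\Sigma_M$, so that $m=r-1$. Zharkov \cite{Zharkov} identifies $\cF^\bullet_0$ with the projective Orlik--Solomon algebra of $M$. Thus $(1+y)P_\Sigma(y)$ is the right side of the identity
\begin{equation}\label{TwoValuations}
\chi(X_E,\lambda_{-1}\cQ_M^\vee\cdot\lambda_y\cS_M^\vee)=\sum_{S\subseteq E}(-1)^{|S|}(-y)^{\rank_MS}.
\end{equation}
By \eqref{OnPermutahedron}, the left side is $(1+y)^r\chi(\Sigma,\Lambda(\gamma_\Sigma))$. We prove \eqref{TwoValuations} for all matroids, including those with loops.

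Both sides depend linearly on the indicator function of the base polytope of $M$. For the left side this is shown in \cite[Section 5]{BEST}, and for the right side it follows from \cite{DF}. The outward Brianchon--Gram formula \cite[Proposition 7.3]{FSS} writes this indicator function as an alternating sum, over chains of sets, of half-open Schubert matroid polytopes. Each of these is an alternating sum of closed Schubert matroid polytopes \cite[proof of Theorem 9.4]{FSS}. So we may assume that $M$ is a Schubert matroid, and hence realizable over $\CC$.

If $M$ has a loop, both sides vanish. Otherwise, let $U$ be the projective arrangement complement of a realization, and let $W\subseteq X_E$ be its wonderful compactification. By \cite[Sections 7 and 8]{BEST}, $W$ is the zero locus of a regular section of a bundle of class $\cQ_M$, and $\cS_M^\vee|_W=\cO_W+\Omega^1_W(\log)$ in $K$-theory. The left side of \eqref{TwoValuations} is therefore $(1+y)\sum_py^p\chi(W,\Omega^p_W(\log))$.

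The cohomology of $U$ is generated by logarithmic $1$-forms \cite{OT}. So Deligne's degeneration theorem \cite{Deligne} gives $\chi(W,\Omega^p_W(\log))=\dim H^p(U)$. The Orlik--Solomon formula for these Betti numbers now gives \eqref{TwoValuations}.
\end{proof}

\section{Cell structures}\label{CellSection}

Fix a divisor $D$, possibly zero. Near a boundary point, each local branch $b$ of the boundary has a coordinate $t_b$ which is infinite along it. This coordinate is well defined up to adding an affine function, and the direction $u_b=\partial/\partial t_b$ is well defined. Polyhedra will have rational slopes, but their vertices may be irrational.

\begin{lemma}\label{Cells}
There is a finite polyhedral complex $\cK$ with support $X^\circ$ having the following properties.
\begin{enumerate}
\item Each cell lies in a chart and has the form $\rho=\sigma+\sum_{b\in I(\rho)}\RR_{\ge0}u_b$, where $\sigma$ is a bounded cell and $I(\rho)$ is a set of branches. The lattice of $\rho$ is the direct sum of the lattice of $\sigma$ and the groups $\ZZ u_b$.
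\item The closure of $\rho$ in $X$ is $\sigma\times[0,\infty]^{I(\rho)}$. For $J\subseteq I(\rho)$, let $\rho^J$ be the open face obtained from the relative interior of $\rho$ by making the coordinates in $J$ infinite. The sets $\rho^J$ partition $X$.
\item The local equations of $D$ are affine on each cell $\rho$, and constant in the directions $u_b$ for $b\in I(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Truncating maxima of multiples of coordinates gives tame bump functions. That is, given a compact set inside an open set, there is a tame function which takes any prescribed maximum on the first and any smaller prescribed minimum off a compact subset of the second.

We first choose a height function for each branch. Take finitely many charts, containing compact sets $K_\alpha\subset\operatorname{int}K'_\alpha$, such that the interiors of the $K_\alpha$ cover $X$. Let $t_b^\alpha$ be the coordinate of the branch $b$ in the chart $\alpha$. By compactness, there is a bound $C_0$ for all the values $|t^\alpha_b-t^{\alpha'}_b|$ at points of $b$ in $K'_\alpha\cap K'_{\alpha'}$. Choose tame functions $\psi_\alpha:X\to[-C_0-1,0]$, equal to $0$ on $K_\alpha$ and to $-C_0-1$ off $K'_\alpha$. At a point $x$ of $b$, define the germ
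\[ h_b=\max_{\alpha\,:\,x\in K'_\alpha}(t_b^\alpha+\psi_\alpha). \]
A term for which $x$ is on the frontier of $K'_\alpha$ is not the maximum near $x$. So these germs agree as $x$ moves along $b$. Each is $t_b$ plus a tame function.

Next we cut off collars. Cover $X$ by finitely many product charts $W\times(R,\infty]^s$ in which the heights have the form $h_i=t_i+g_i(w)$ and $D$ has an equation depending only on $w\in W$. Cover $X$ also by slightly smaller product charts, with closures inside these.

Let $C$ be large. On the overlap of two of the smaller charts, a height of one which exceeds $C-1$ agrees locally with a height of the other, and their directions $u$ agree. Indeed, a sequence of counterexamples with $C\to\infty$ would accumulate at a point of the relevant branch lying in both of the larger charts, and near that point the statement holds by construction.

So heights exceeding $C-1$ are meaningful on $X$. Let $Y\subseteq X^\circ$ be the compact set where no height exceeds $C$. Lowering heights to $C$ along the directions $u_b$ retracts $X$ onto $Y$. The fiber over a point is $[0,\infty]^I$, where $I$ is the set of heights equal to $C$ at that point.

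Finally we subdivide $Y$. Cover it by the interiors of finitely many compact sets, each in a chart of $X^\circ$. For each of these sets, with chart coordinates $z_j$, take a bump function $\phi\ge0$ supported in the chart. Arrange that $\phi$ attains its maximum on the whole compact set, and that this maximum exceeds every $|z_j|$ on the support of $\phi$. Together, all the functions $\phi$ and $\max(-\phi,\min(\phi,z_j))$ define an injective tame map $Y\to\RR^N$. Near each point, its components include the coordinates of a chart.

Cover $Y$ by finitely many polytopes, each lying in one of these compact sets and in one of the smaller product charts. Choose them so that this map, the heights and the equation of $D$ are affine on each. Slice $\RR^N$ by enough hyperplanes of rational slope to cut out the images of all these polytopes and their faces. This makes $Y$ a polyhedral complex.

Attach to each cell $\sigma$ the orthants spanned by directions $u_b$ for which $h_b=C$ on $\sigma$. Since the $h_b$ have integer slopes, the lattices split as in (1). Properties (2) and (3) hold by construction.
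\end{proof}

For $\rho\in\cK$, let $L_\rho$ be its tangent space. The tangent cones along $\rho$ of the cells containing it, taken modulo $L_\rho$, form a matroidal fan $\Sigma_\rho$. The local cone at a point of $\rho^J$ is isomorphic to $|\Sigma_\rho|\times\RR^{\dim\rho-|J|}$.

\begin{lemma}\label{Unimodular}
In proving Theorem~\ref{HRR}, Theorem~\ref{DivisorRR} and Corollary~\ref{OmegaCor}, we may assume that the bounded cells of $\cK$ form a simplicial complex of unimodular simplices.
\end{lemma}

\begin{proof}
Up to translation, the polytopes with a given normal fan correspond to the assignments of positive lengths to the edges for which every two-dimensional face closes up \cite{McMullen}. Impose these closing conditions for all bounded cells at once. They are homogeneous linear equations with integer coefficients in the lattice lengths of the edges. They have a positive real solution, so they have a positive integer solution.

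Replace each bounded cell by the polytope with these new edge lengths, keep the factors $[0,\infty]^I$, and glue as before. Around each cell, the new cells fit together in the same fan as the old ones did. Using these fans as charts, we obtain a tropical manifold $X'$. Using the old local equations on them, we obtain a divisor $D'$.

A homeomorphism $X\to X'$ matching the cells identifies the sheaves $\cF^p$, the fundamental classes, the cycles $\csm$ and the corner loci of $D$ and $D'$. It also identifies the local cones and local equations. So both sides of each formula are unchanged.

The bounded cells of $X'$ form a compact complex of lattice polytopes. By \cite[Chapter III, Theorem 4.1]{KKMS}, this complex has a unimodular triangulation after all lengths are multiplied by a suitable positive integer. Extend the triangulation to the unbounded cells by taking products with orthants.
\end{proof}

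\textbf{We make this assumption in Sections~\ref{FamilySection} and~\ref{SumSection}.} Every $\Sigma_\rho$ is then unimodular. For a bounded cell $\sigma$, the rays of $\Sigma_\sigma$ are of two kinds. There is one for each vertex $w\notin\sigma$ such that $\sigma\cup w$ is a simplex, and one for each cell $\sigma+\RR_{\ge0}u_b$. We write $x_b$ for the class of a ray of the second kind.

\section{Families of Chow classes}\label{FamilySection}

If $\rho\subseteq\rho'$, then $\Sigma_{\rho'}$ is a star in $\Sigma_\rho$. A \newword{family} is a collection of classes $a_\rho\in A(\Sigma_\rho)$, for $\rho\in\cK$, which is compatible with the restriction maps. Since the vertices of a cell are connected by its bounded edges, it is enough to give classes at the vertices which agree along bounded edges. Families form a graded ring $\cA$, and we write $\deg_\rho(a)=\deg(a_\rho)$.

A family $a$ of degree $k$ determines a cycle $Z(a)$ of codimension $k$, in which the closure of each cell $\rho$ of that codimension has weight $\deg_\rho(a)$. We will use the following families.
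\begin{itemize}
\item The classes $\gamma_{\Sigma_\rho}$ form a family $\gamma$. The cycle $Z(\gamma)$ is the part of $\csm(X)$ not contained in the boundary.
\item The local equations of $D$ give a family $\delta_D$ of degree one, and $Z(\delta_D)$ is the corner locus.
\item For a vertex $v$, the barycentric coordinate of $v$ extends to a function on $X^\circ$ that is constant in the directions $u_b$. It gives a family $\delta_v$ of degree one. These functions add up to $1$, so
\begin{equation}\label{SumZero}
\sum_v\delta_v=0 .
\end{equation}
If $\sigma$ is bounded and $v\notin\sigma$, then $(\delta_v)_\sigma$ is the class of the ray $\sigma\cup v$, or is zero if there is no such simplex.
\item For a power series $f$ with $f(0)=1$, the products $\prod_bf(x_b)$ at the vertices agree along bounded edges, and so define a family. Let $\epsilon_j$ be the part of degree $j$ of $\prod_b(1+x_b)$.
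\end{itemize}

We use the usual sign conventions for cup and cap products, under which capping with the class of a divisor is intersection with that divisor. The signs in the chain-level formulas below depend only on the degrees involved. The example $X=[-\infty,\infty]^d$ then shows that the final signs are positive, so we do not track them.

\begin{prop}\label{Phi}
There is a ring homomorphism $\Phi:\cA\to\bigoplus_kH^{k,k}(X)$ such that $\Phi(a)$ is the class of $Z(a)$. In particular, $\int_X\Phi(a)=\sum_v\deg_v(a)$, the sum being over the vertices of $\cK$.
\end{prop}

\begin{proof}
Place the barycenter of a cell $\rho$ at the point $(\text{barycenter of }\sigma,\infty,\dots,\infty)$ of its closure $\sigma\times[0,\infty]^{I(\rho)}$. This triangulates $X$ by the order complex of $\cK$. The open simplex $(\rho_0<\dots<\rho_m)$ lies in $\rho_m^{I(\rho_0)}$. On this simplex, $\cF^p$ consists of the forms on the tangent cone along $\rho_m$ that are pulled back from the quotient by the vectors $u_b$ with $b\in I(\rho_0)$. Let $\cG^p\subseteq\cF^p$ consist of those pulled back from the quotient by all of $L_{\rho_0}$. Then $\cG^\bullet$ is a subsheaf of rings.

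Let $B_\rho$ be the subcomplex of chains with $\rho_0\supseteq\rho$. It is the order complex of the cones of $\Sigma_\rho$. So $B_\rho$ is identified with $\overline{\Sigma_\rho}$, and this identifies $\cG^p|_{B_\rho}$ with the sheaf $\cF^p$ of $\overline{\Sigma_\rho}$.

The closed sets $B_v$, for vertices $v$, cover $X$. Their nonempty intersections are the $B_\sigma$ for bounded cells $\sigma$. By Theorem~\ref{APThm}, the Mayer--Vietoris spectral sequence for $\cG^k$ is concentrated in the row $q=k$. Hence restriction is an isomorphism
\[ H^k(X,\cG^k)\ \cong\ \ker\Big(\bigoplus_{\dim\sigma=0}A^k(\Sigma_\sigma)\longrightarrow\bigoplus_{\dim\sigma=1}A^k(\Sigma_\sigma)\Big)=\cA^k, \]
and it respects products. Define $\Phi$ as its inverse followed by the map induced by $\cG^k\subseteq\cF^k$.

Let $\vol_\rho$ denote the generator of the top exterior power of the lattice of an oriented cell $\rho$. The class $[X]$ is the sum of the simplices $(\rho_0<\dots<\rho_d)$, with coefficients $\pm\vol_{\rho_d}$. Represent $a\in\cA^k$ by a cocycle $\alpha$ with values in $\cG^k$. Compute $\alpha\cap[X]$ by the Alexander--Whitney formula which evaluates $\alpha$ on the back face and keeps the front face.

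Put $\rho=\rho_{d-k}$. The form $\alpha(\rho<\dots<\rho_d)$ is pulled back from the quotient by $L_\rho$. So contracting it with $\vol_{\rho_d}$ gives $\vol_\rho$ times its value on the volume element of $L_{\rho_d}/L_\rho$. Summing over back faces, the coefficient of $(\rho_0<\dots<\rho)$ is $\langle\alpha,[B_\rho]\rangle\vol_\rho=\deg_\rho(a)\vol_\rho$. The resulting chain is the subdivision of $Z(a)$.
\end{proof}

\begin{prop}\label{ChernFamily}
We have $c(X)=\Phi\big(\gamma\prod_b(1+x_b)\big)$.
\end{prop}

\begin{proof}
For a cycle $Z=\sum_\rho w(\rho)\overline\rho$, put
\[ Z^{(j)}=\sum_\rho w(\rho)\sum_{J\subseteq I(\rho),\ |J|=j}\overline{\rho^J}. \]
The description of $\csm(X)$ in charts says that $\csm(X)=\sum_jZ(\gamma)^{(j)}$. By Proposition~\ref{Phi}, it is enough to prove that $\Phi(\epsilon_j)\cap[Z]=[Z^{(j)}]$.

For $b\in I(\rho)$, choose a linear form $m_{\rho,b}$ on the tangent cone along $\rho$. We require that it take the value $1$ on $u_b$, and vanish on the other directions $u_{b'}$ of $\rho$ and on the bounded factor of $\rho$. Put $m_{\rho,b}=0$ if $b\notin I(\rho)$. On each $B_v$, the formula
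\[ \alpha_b(\rho<\rho')=m_{\rho',b}-m_{\rho,b} \]
defines the usual cocycle for the toric divisor $x_b$. It takes values in $\cG^1$. Put
\[ \alpha=\frac1{j!}\sum_{b_1,\dots,b_j\text{ distinct}}\alpha_{b_1}\cup\dots\cup\alpha_{b_j}. \]
The value of $\alpha$ on a chain involves only the branches of the largest cell of that chain. So $\alpha$ is a cocycle on all of $X$, even if the branches cannot be labelled globally. It represents $\epsilon_j$.

Now compute $\alpha\cap[Z]$ by the other Alexander--Whitney formula, evaluating on front faces. A front face is a chain $\rho_0<\dots<\rho_j$ with $\dim\rho_i=i$. A term of $\alpha$ vanishes on it unless $b_i\in I(\rho_i)$ for all $i$. This forces $\rho_i=\rho_0+\sum_{l\le i}\RR_{\ge0}u_{b_l}$. The term is then $\frac1{j!}\,m_{\rho_1,b_1}\wedge\dots\wedge m_{\rho_j,b_j}$, whose value on $u_{b_1}\wedge\dots\wedge u_{b_j}$ is $1/j!$.

Put $J=\{b_1,\dots,b_j\}$. Contracting this term with $\vol_\rho$ and reducing modulo the $u_{b_i}$ gives $1/j!$ times the volume element of $\rho^J$. The $j!$ orderings of $J$ contribute equally. The back faces $(\rho_j<\dots<\rho)$ that occur are exactly the maximal simplices of the closure of $\rho^J$. So we obtain $Z^{(j)}$.
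\end{proof}

\section{Proofs of Theorems~\ref{HRR} and~\ref{DivisorRR}}\label{SumSection}

The next proposition converts a sum over vertices into an alternating sum over all bounded cells.

\begin{prop}\label{Localization}
For every family $a$,
\[ \int_X\Phi(a)\Td(X)=\sum_{\sigma\ \mathrm{bounded}}(-1)^{\dim\sigma}\,\chi(\Sigma_\sigma,a_\sigma). \]
\end{prop}

\begin{proof}
Put $a'=a\Td(\gamma)\prod_b\td(x_b)$. By Propositions~\ref{Phi} and~\ref{ChernFamily}, the left side is $\sum_v\deg_v(a')$. By the description of the rays of $\Sigma_\sigma$,
\begin{equation}\label{LocalTerm}
\chi(\Sigma_\sigma,a_\sigma)=\deg_\sigma\Big(a'\prod_{w\notin\sigma}\td(\delta_w)\Big).
\end{equation}

Introduce a variable $T_v$ for each vertex. We define a linear functional $\ell$ on the power series in the $T_v$ with coefficients in $\cA$ and zero constant term. Consider a monomial $\prod_{v\in\sigma}T_v^{n_v}$ with every $n_v>0$. For $g\in\cA$, put
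\[ \ell\Big(g\prod_{v\in\sigma}T_v^{n_v}\Big)=\deg_\sigma\Big(g\prod_{v\in\sigma}\delta_v^{n_v-1}\Big) \]
if $\sigma$ is a simplex, and let this value be $0$ otherwise. Only finitely many monomials can contribute.

For $w\in\sigma$, the class $\prod_{v\in\sigma\setminus w}\delta_v$ on $\Sigma_w$ is the class of the cone of $\sigma$ if $\sigma$ is a simplex, and is zero if not. Checking on monomials, we deduce that
\begin{equation}\label{Functional}
\ell(T_w\,G(T))=\deg_w(G(\delta))
\end{equation}
for every vertex $w$ and every power series $G$.

Put $T_+=\sum_vT_v$. By \eqref{SumZero} and \eqref{Functional}, $\ell$ vanishes on all multiples of $T_wT_+$. Consequently
\[ \ell\Big(a'\,(1-e^{-T_+})\prod_v\td(T_v)\Big)=\ell(a'T_+)=\sum_v\deg_v(a'). \]
On the other hand,
\[ 1-e^{-T_+}=\sum_{\sigma\ne\emptyset}(-1)^{|\sigma|-1}\prod_{v\in\sigma}(1-e^{-T_v}), \]
where $\sigma$ runs over sets of vertices. Since $(1-e^{-T})\td(T)=T$, the same value of $\ell$ equals
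\[ \sum_{\sigma\ne\emptyset}(-1)^{|\sigma|-1}\,\ell\Big(a'\prod_{v\in\sigma}T_v\prod_{w\notin\sigma}\td(T_w)\Big). \]
By \eqref{Functional}, the value of $\ell$ in the term for $\sigma$ is \eqref{LocalTerm} if $\sigma$ is a simplex, and is zero otherwise.
\end{proof}

Taking $a=1$ and using $\chi(\Sigma_\sigma,1)=1$ already proves Conjecture~\ref{ToddConj}, because $X$ retracts onto the union of the bounded cells.

\begin{proof}[Proof of Theorem~\ref{HRR}]
Put $\theta=y/(1+y)$, so that $(1+ye^{-x})/(1+y)=1-\theta(1-e^{-x})$. By Proposition~\ref{ChernFamily}, the integrand in the theorem is $\Phi(a)\Td(X)$, where
\[ a=(1+y)^d\,\Lambda(\gamma)\prod_b\big(1-\theta(1-e^{-x_b})\big). \]
Apply Proposition~\ref{Localization}, and expand the product as a sum over sets $J$ of branches at $\sigma$. Since $(1-e^{-x_b})\td(x_b)=x_b$, we have
\[ \chi\Big(\Sigma_\sigma,\ \Lambda(\gamma)\prod_{b\in J}(1-e^{-x_b})\Big)=\chi(\Sigma_\rho,\Lambda(\gamma)) \]
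if $\rho=\sigma+\sum_{b\in J}\RR_{\ge0}u_b$ is a cell. If it is not a cell, the left side is zero. The fan $\Sigma_\rho$ has dimension $d-\dim\rho$. So Proposition~\ref{LocalRR} shows that the integral equals
\begin{equation}\label{CellSum}
\sum_{\rho\in\cK}(-1)^{\dim\rho}\,\theta^{|I(\rho)|}\,(1+y)^{\dim\rho}\,P_{\Sigma_\rho}(y).
\end{equation}

We now compute the other side. The sheaves $\cF^p$ are constant on each open cell $\rho^J$, and their ranks there have generating function $(1+y)^{\dim\rho-|J|}P_{\Sigma_\rho}(y)$. As $X$ is compact,
\[ \sum_{p,q}(-1)^qh^{p,q}(X)y^p=\sum_\rho\ \sum_{J\subseteq I(\rho)}(-1-y)^{\dim\rho-|J|}P_{\Sigma_\rho}(y). \]
Since $1-1/(1+y)=\theta$, summing over $J$ gives \eqref{CellSum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{DivisorRR}]
By Lemma~\ref{Invariance}, $\chi_x(D)=\chi(\Sigma_\rho,e^{\delta_D})$ for every $x\in\rho^J$. The sum $\sum_{J\subseteq I(\rho)}(-1)^{\dim\rho-|J|}$ vanishes unless $\rho$ is bounded. So $\int_X\chi_x(D)\,d\chi$ is the right side of Proposition~\ref{Localization} for $a=e^{\delta_D}$. The left side is $\RRn(X;D)$, by Proposition~\ref{Phi}.
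\end{proof}

\begin{example}
Let $X$ be a trivalent metric graph of genus $g\ge2$, subdivided so as to be simplicial. Bivalent vertices cancel against the extra edges in \eqref{CellSum}. The $2g-2$ trivalent vertices have $P_\Sigma=1+2y$, and there remain $3g-3$ edges. So \eqref{CellSum} is
\[ (2g-2)(1+2y)-(3g-3)(1+y)=(1-g)(1-y). \]
This agrees with $\frac{1-y}2\int_Xc_1(X)$, since $\int_Xc_1(X)=2-2g$.
\end{example}

\section{Two special kinds of divisor}\label{SpecialSection}

\subsection{Hypersurfaces in moderate position}
Let $H_m\subset\RR^m/\RR(1,\dots,1)$ be the set where the minimum coordinate is attained at least twice.

\begin{lemma}\label{LocalModel}
Let $D$ be a hypersurface in moderate position, and let $x\in D$. For some $m\ge2$ and some matroidal fan $\Pi$, the local cones of $D$ and $X$ at $x$ are isomorphic to $\Pi\times H_m\subset\Pi\times\RR^{m-1}$.
\end{lemma}

\begin{proof}
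Passing to local cones, we may assume that $x$ is the origin of $\Berg(M')\subset\Berg(M)$. Every flat of $M'$ is a flat of $M$, and the ranks differ by one. So there is a matroid $N$ on $E\sqcup e$ with $N\setminus e=M$ and $N/e=M'$ \cite[Section 7.3]{Oxley}.

Let $K\cup e$ be the connected component of $N$ containing $e$, and let $E_1,\dots,E_m$ be the components of $M$ inside $K$. By \cite[Section 7.1]{Oxley}, $N|(K\cup e)$ is the series connection at $e$ of the matroids
\[ N_i=\big(N/(K\setminus E_i)\big)\,|\,(E_i\cup e). \]
Thus $e$ is in the closure of a flat $F$ of $M$ exactly when, for every $i$, it is in the closure of $F\cap E_i$ in $N_i$.

We claim that every $N_i/e$ has a loop. Suppose that $N_i/e$ does not. Put $S=K\setminus E_i$, and let $z$ be a small positive multiple of $e_S$. Then $\gr^zM=M$, while $\gr^zM'$ is obtained from $M$ by replacing the summand $M|E_i$ with $N_i/e$. This matroid is loop-free, so $z\in D$. Every component of $M$ is a union of components of $\gr^zM'$. So at $z$ the lineality space of $D$ contains that of $X$, contradicting moderate position.

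Choose a loop $f_i$ of each $N_i/e$, so that $f_i$ is parallel to $e$ in $N_i$. Since $M'$ is loop-free, $m\ge2$. A flat of $M$ spans $e$ exactly when it contains all the $f_i$. The $f_i$ lie in different components of $M$. Hence the flats of $M'$ are the flats of $M$ which omit none, or at least two, of the $f_i$. In other words, $\Berg(M')$ is the preimage of $H_m$ under the map $z\mapsto(z_{f_1},\dots,z_{f_m})$. The vectors $e_{E_i}$ lie in the lineality space of $\Berg(M)$ and give an integral splitting of this map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Moderate}]
In the model of Lemma~\ref{LocalModel}, $D$ is the corner locus of $z_1-\min_iz_i$. Two local equations with the same corner locus differ by an affine function, by the Poincar\'e duality in Theorem~\ref{APThm}. So $D$ is a divisor.

On the fan of $\PP^{m-1}$, the function $z_1-\min_iz_i$ has the class of a hyperplane. Lemma~\ref{Invariance} and Proposition~\ref{LocalRR} give
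\[ \chi_x(D)=\chi(\PP^{m-1},\cO(1))=m . \]
If $U_x$ is a small conical neighborhood of $x$, then $U_x\setminus D$ has $m$ components, each contractible. So $\chi_x(D)=\chi(U_x\setminus D)$. For $x\notin D$, both of these numbers are $1$.

Let $j:X\setminus D\to X$ be the inclusion. The stalk of $Rj_*\RR$ at $x$ has Euler characteristic $\chi(U_x\setminus D)$. As $X$ is compact,
\[ \chi(X\setminus D)=\int_X\chi(U_x\setminus D)\,d\chi=\int_X\chi_x(D)\,d\chi . \]
By Theorem~\ref{DivisorRR}, this is $\RRn(X;D)$.
\end{proof}

\subsection{The anticanonical class}

\begin{proof}[Proof of Corollary~\ref{OmegaCor}]
Apply Proposition~\ref{Localization} to $e^{\gamma_1}$, where $\gamma_1$ is the part of $\gamma$ of degree one. By Lemma~\ref{Invariance} and \eqref{OnPermutahedron}, the local term at a point $x$ is $\chi(X_E,\lambda_{-1}\cQ_M^\vee\cdot\det\cQ_M^\vee)$, where $M=M_x$.

Let $r$ be the rank of $M$, and let $\eta_1,\dots,\eta_{|E|-r}$ be the Chern roots of $\cQ_M$ defined in \cite[Section 3.2]{FSS}. Since $M$ has no coloops, $\eta_1$ is the class called $\alpha$ there. The exceptional Riemann--Roch formula \cite[Theorem D]{BEST} therefore turns our Euler characteristic into
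\[ \int_{X_E}c_{|E|-r}(\cQ_M)\,\frac{\prod_{j\ge1}(1-\eta_j)}{1-\alpha}=\int_{X_E}c_{|E|-r}(\cQ_M)\prod_{j\ge2}(1-\eta_j). \]
By \cite[Corollary 3.9]{FSS}, this is $(-1)^{r-\kappa(M)}\omega(M)$.
\end{proof}

\begin{thebibliography}{KKMS}

\bibitem[AP]{AP} O. Amini and M. Piquerez, \emph{Tropical Feichtner--Yuzvinsky and positivity criterion for fans}, preprint, 2024.

\bibitem[BEST]{BEST} A. Berget, C. Eur, H. Spink and D. Tseng, \emph{Tautological classes of matroids}, Invent. Math. \textbf{233} (2023).

\bibitem[Car]{Cartwright} D. Cartwright, \emph{Combinatorial tropical surfaces}, preprint, 2015.

\bibitem[Che]{Cheng} R. Cheng, \emph{On the tangent bundle and the divisor theory of a general matroid}, preprint, 2025.

\bibitem[Del]{Deligne} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[DF]{DF} H. Derksen and A. Fink, \emph{Valuative invariants for polymatroids}, Adv. Math. \textbf{225} (2010).

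\bibitem[FSS]{FSS} A. Fink, K. Shaw and D. E Speyer, \emph{The omega invariant of a matroid}, arXiv:2411.19521.

\bibitem[FR]{FR} G. Fran\c{c}ois and J. Rau, \emph{The diagonal of tropical matroid varieties and cycle intersections}, Collect. Math. \textbf{64} (2013).

\bibitem[Ful]{Fulton} W. Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.

\bibitem[GS]{GS} A. Gross and F. Shokrieh, \emph{A sheaf-theoretic approach to tropical homology}, J. Algebra \textbf{635} (2023).

\bibitem[IKMZ]{IKMZ} I. Itenberg, L. Katzarkov, G. Mikhalkin and I. Zharkov, \emph{Tropical homology}, Math. Ann. \textbf{374} (2019).

\bibitem[JRS]{JRS} P. Jell, J. Rau and K. Shaw, \emph{Lefschetz $(1,1)$-theorem in tropical geometry}, \'Epijournal G\'eom. Alg\'ebrique \textbf{2} (2018).

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

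\bibitem[LLPP]{LLPP} M. Larson, S. Li, S. Payne and N. Proudfoot, \emph{$K$-rings of wonderful varieties and matroids}, Adv. Math. \textbf{441} (2024).

\bibitem[LRS20]{LRS20} L. L\'opez de Medrano, F. Rinc\'on and K. Shaw, \emph{Chern--Schwartz--MacPherson cycles of matroids}, Proc. Lond. Math. Soc. \textbf{120} (2020).

\bibitem[LRS23]{LRS23} L. L\'opez de Medrano, F. Rinc\'on and K. Shaw, \emph{Chern classes of tropical manifolds}, preprint, 2023.

\bibitem[McM]{McMullen} P. McMullen, \emph{Weights on polytopes}, Discrete Comput. Geom. \textbf{15} (1996).

\bibitem[OT]{OT} P. Orlik and H. Terao, \emph{Arrangements of hyperplanes}, Springer, 1992.

\bibitem[Oxl]{Oxley} J. Oxley, \emph{Matroid theory}, second edition, Oxford University Press, 2011.

\bibitem[Rau]{Rau} J. Rau, \emph{The tropical Poincar\'e--Hopf theorem}, J. Combin. Theory Ser. A \textbf{196} (2023).

\bibitem[Sha]{Shaw} K. Shaw, \emph{Tropical surfaces}, preprint, 2015.

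\bibitem[Sul]{Sullivan} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $\mathrm{SL}_n(\ZZ)$ est nulle}, C. R. Acad. Sci. Paris \textbf{281} (1975).

\bibitem[Tsu]{Tsutsui} Y. Tsutsui, \emph{The complement of tropical curves in moderate position on tropical surfaces}, preprint, 2024.

\bibitem[Zha]{Zharkov} I. Zharkov, \emph{The Orlik--Solomon algebra and the Bergman fan of a matroid}, J. G\"okova Geom. Topol. \textbf{7} (2013).

\end{thebibliography}

\end{document}
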